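\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cdim}{\operatorname{Confdim}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\wK}{\widetilde K}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Coboundary expansion and conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kielak and Nowak showed that expansion in codimension two along a residual chain of covers of a compact manifold forces the fundamental group to be hyperbolic. We prove that for normal (more generally, Farber) chains of $\ZZ_2$-coboundary expanders the boundary of the group must have conformal dimension less than $2$. This excludes all closed aspherical manifolds of dimension at least $3$. For virtually compact special groups and torsion-free coefficients, we show that the same condition is equivalent to the existence of a Farber chain of cocycle expanders.
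\end{abstract}

\maketitle

\section{Introduction}

Coboundary expansion, which goes back to Linial--Meshulam \cite{LM}, Gromov \cite{Gr} and Dotterrer--Kahle \cite{DK}, is a higher-dimensional version of the Cheeger constant of a graph. It combines two requirements: cohomology vanishes, and every coboundary has a primitive of comparable Hamming norm. The second requirement alone is called cocycle expansion.

As with graphs, it is natural to look for expanders among the finite covers of a fixed space $X$. Let $G=\pi_1(X)$, and let $(N_i)_i$ be a descending chain of finite-index subgroups. The chain is \emph{residual} if its intersection is trivial. We call it a \emph{Farber chain} if, in addition, for every $g\ne1$ the proportion of points of $N_i\backslash G$ fixed by $g$ tends to $0$. Every residual chain of normal subgroups is Farber.

Kielak and Nowak \cite{KN} proved that if $X$ is a compact $n$-manifold and the covers along a residual chain form an $(n-2)$-cocycle expander, then $G$ is hyperbolic. We ask which hyperbolic groups actually occur. The answer involves the (Ahlfors regular) \emph{conformal dimension} $\Cdim\partial G$, the infimum of the Hausdorff dimensions of Ahlfors regular metrics on $\partial G$ that are quasisymmetric to a visual metric. For elementary groups we set it to be $0$.

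\begin{theorem}\label{main}
Let $X$ be a compact connected triangulated $n$-manifold with $n\ge3$, let $(N_i)_i$ be a Farber chain in $G=\pi_1(X)$, and suppose that the covers $X_i=N_i\backslash\widetilde X$ form an $(n-2)$-cocycle expander over an abelian group $\A$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\A$ has non-trivial torsion, and $(X_i)_i$ is an $(n-2)$-coboundary expander;
\item[(b)] $\A$ has elements of arbitrarily large finite order;
\item[(c)] $\A$ has an element of infinite order, and $G$ is linear over $\mathbb C$.
\end{enumerate}
Then $G$ is hyperbolic and $\Cdim\partial G<2$.
\end{theorem}

Case (a) includes the classical coefficients $\ZZ_2$. The Farber condition cannot be omitted, as an example at the end of the article shows. Our second theorem provides a converse. It applies to every cubulated hyperbolic group, by Agol's theorem \cite{Ag}.

\begin{theorem}\label{converse}
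Let $X$ be a compact connected triangulated $n$-manifold with $n\ge3$, suppose that $G=\pi_1(X)$ is virtually compact special, and let $\A\ne0$ be torsion-free. The covers along some Farber chain form an $(n-2)$-cocycle expander over $\A$ if and only if $G$ is hyperbolic and $\Cdim\partial G<2$.
\end{theorem}

We record two consequences. Conformal dimension bounds topological dimension from above, so by Bestvina--Mess \cite{BM} the groups in Theorem~\ref{main} have virtual cohomological dimension at most $2$.

\begin{corollary}\label{aspherical}
No Farber chain of covers of a closed aspherical manifold of dimension $n\ge3$ is an $(n-2)$-coboundary expander over $\ZZ_2$.
\end{corollary}

If such a chain is merely a cocycle expander over $\ZZ_2$, then Proposition~\ref{torsion} below shows that the $2$-torsion of $H^{n-1}(X_i;\ZZ)$ grows exponentially in the degree of the cover.

Next, for $p\ge5$ and $q\ge3$ let $\Gamma_{p,q}$ be the graph product of copies of $\ZZ_q$ over a cycle of length $p$. It is hyperbolic and virtually compact special, and Bourdon \cite{B1} computed the conformal dimension of its boundary to be $1+\log(q-1)/\operatorname{arccosh}\frac{p-2}{2}$.

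\begin{corollary}
A compact manifold of dimension $n\ge 3$ with fundamental group $\Gamma_{p,q}$ has a Farber chain of covers forming an $(n-2)$-cocycle expander over $\ZZ$ if and only if $q\le p-2$.
\end{corollary}

For $q=p-2$ the conformal dimensions tend to $2$, so the constant in Theorem~\ref{main}(c) is optimal.

Related filling problems for the $\ell^1$-norm, and their connections with torsion, were studied by Zung \cite{Zu} and Rudd \cite{Ru}. In particular, residual towers with vanishing first Betti numbers are known to have no uniform integral $\ell^1$ filling inequality; see \cite{Ru}. Our use of conformal dimension builds on its relation to $\ell^p$-cohomology, developed by Bourdon, Pajot and Kleiner \cite{BP,BK,B2}.

\section{Expansion and fillings}

All triangulations are piecewise linear. We write $\partial$ for the differential, $\partial^*$ for the codifferential, $\|\cdot\|_\Ham$ for the cardinality of the support, and $\|\cdot\|$ for the $\ell^2$-norm. The sequence $(X_i)_i$ is a \emph{$k$-cocycle expander} over $\A$ if there is $\lambda>0$ such that
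\[
\|\partial^*c\|_\Ham\ge\lambda\min_{z\in Z^k(X_i;\A)}\|c-z\|_\Ham
\]
for all $i$ and all $c\in C^k(X_i;\A)$. It is a \emph{$k$-coboundary expander} if moreover $H^k(X_i;\A)=0$ for all $i$.

When $X$ has boundary, cochains are taken relative to it. Poincar\'e duality requires this convention, both here and in \cite{KN}: with absolute cochains, the covers of $T^2\times D^3$ would form a $3$-coboundary expander.

Let $K$ be the complex of a finite presentation of $G$, and put $K_i=N_i\backslash\wK$. Chains on $K_i$ are twisted by the orientation character of $X$, which will only affect signs.

\begin{lemma}\label{duality}
The sequence $(X_i)_i$ is an $(n-2)$-cocycle expander over $\A$ if and only if there is $\kappa$ such that, for all $i$, every $b\in B_1(K_i;\A)$ equals $\partial q$ for some $q$ with $\|q\|_\Ham\le\kappa\|b\|_\Ham$.
\end{lemma}

\begin{proof}
With the dual cell complex of $X$ in place of $K$, this is Poincar\'e duality, as in \cite{KN}. The universal covers of the two complexes are simply connected. Hence there are equivariant chain maps $f,f'$ between them in degrees at most $2$, and equivariant homotopies from the two compositions to the identity in degrees at most $1$. On all covers these maps increase Hamming norms by a bounded factor. If $q$ fills $f(b)$, then $f'(q)+h(b)$ fills $b$, where $h$ is the homotopy.
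\end{proof}

We identify the vertices of $\wK$ with $G$. We denote the word metric by $d$, word length by $|\cdot|$, and balls and spheres around $1$ by $B(r)$ and $S(r)$. Distances between cells are measured between their base vertices, and $\ell\ge1$ bounds the lengths of the relators. For each $y\in G$ we fix a geodesic $\gamma_y$ from $1$ to $y$, which we also view as a $1$-chain.

Put $I=[G:N_i]$. Fix a lift to $G$ of every vertex $\omega$ of $K_i$. For a finite chain $u$ in $\wK$, let $\omega u$ be the image in $K_i$ of the translate of $u$ by this lift. We call $\omega$ \emph{generic} if $g\mapsto\omega g$ is injective on a large ball. The radius of this ball is always fixed after all other parameters but before $i$, so in a Farber chain all but $o(I)$ vertices are generic. A \emph{segment} is a path $\omega\gamma_y$ with $\omega$ generic.

Apart from hyperbolicity, the following is the only consequence of cocycle expansion that we will use.

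\begin{lemma}\label{isolated}
Suppose that $(X_i)_i$ is an $(n-2)$-cocycle expander over $\A$. For every $\theta>0$ there is $R$ with the following property. Let $s_1,\dots,s_J$ be segments such that $\sum a_js_j$ is a boundary, where $a_j\in\A\smallsetminus\{0\}$. Call a vertex of $s_j$ \emph{isolated} if it is further than $R$ from the endpoints of $s_j$ and from every $s_k$ with $k\ne j$. Then the number of isolated vertices is at most $\theta$ times the total length of the segments.
\end{lemma}

\begin{proof}
Let $q$ be a filling given by Lemma~\ref{duality}, and let $R=2r$ be large. We claim that the $r$-ball around an isolated vertex $x$ contains at least $cr^2$ cells of $\supp q$, where $c>0$ depends only on $\ell$. A proportion of at least $1/(2R+1)$ of the isolated vertices can be chosen with disjoint $r$-balls, so the claim gives the lemma with $\theta=\kappa(2R+1)/(cr^2)$.

Lift $q$ to $\wK$, and parametrise the lifted segment $s$ so that $s(0)=x$. For an integer $t$ with $|t|\le r/4$, let $\xi_t$ be the coboundary of the indicator function of the ball of radius $r+t$ around $s(-r)$. Its support contains exactly one edge $e_t$ of $s[-r,r]$. Let $T$ be the set of cells of $\supp q$ that can be reached from $e_t$ by a sequence of cells of $\supp q$ in which consecutive cells share an edge of $\supp\xi_t$. Let $\xi$ be the restriction of $\xi_t$ to $e_t$ and the edges of cells in $T$. Then $\partial^*\xi$ vanishes on $\supp q$.

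If $T$ were contained in the $r$-ball around $x$, we would get $0=\langle\xi,\partial q\rangle=\pm a_j$. So $T$ leaves this ball, and at least $r/(2\ell)$ cells of $\supp q$ in the ball have an edge in $\supp\xi_t$. Each cell is counted for at most $\ell$ values of $t$, which proves the claim.
\end{proof}

\section{Sieves and conformal dimension}

In this section $G$ is a non-elementary hyperbolic group. Let $(x|y)_g$ be the Gromov product, with the subscript omitted when $g=1$. Fix $\delta\ge1$ such that triangles are $\delta$-thin and $(x|z)_g\ge\min\{(x|y)_g,(y|z)_g\}-\delta$ always holds. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Sieves}
Fix $D\ge\delta+1$. An edge path is \emph{wide} if it contains vertices $a,b$ with $(a|b)\le D$. For $s>D+\delta$ and a path $\gamma$ in $\{x:|x|\ge s\}$, let $\pr_s\gamma$ be the set of points of $S(s)$ that lie on a geodesic from $1$ to a vertex of $\gamma$. A \emph{sieve of level $s$} is a function $\rho\colon S(s)\to[0,\infty)$ whose sum over $\pr_s\gamma$ is at least $1$ for every wide path $\gamma$ in $\{x:|x|\ge s\}$.

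Such a path $\gamma$ has the following two properties.
\begin{enumerate}
\item[(W1)] The set $\pr_s\gamma$ contains a sequence with steps of length at most $4\delta+1$ whose ends have Gromov product at most $D$.
\item[(W2)] If $x\in\gamma$ and $g\in S(s)$ lies on a geodesic $[1,x]$, then $(a|x)_g\le\delta$ for some $a\in\gamma$.
\end{enumerate}
For the first, project the vertices of $\gamma$ one by one. For the second, choose $a\in\gamma$ with $(a|x)\le D+\delta$. Then $(a|g)\ge(a|x)-\delta$ and $(a|x)_g=(a|x)-(a|g)$.

The next lemma is a form of the familiar submultiplicativity of combinatorial modulus; compare \cite{CP}.

\begin{lemma}\label{product}
If $\rho,\rho'$ are sieves of levels $s,s'$, then
\[
(\rho\star\rho')(z)=\sum_{d(gh,z)\le6\delta}\rho(g)\rho'(h),\qquad z\in S(s+s'),
\]
is a sieve, and $\|\rho\star\rho'\|_p\le C_\star\|\rho\|_p\|\rho'\|_p$ for $1\le p\le2$, where $C_\star$ depends only on $K$.
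\end{lemma}

\begin{proof}
Let $\gamma$ be a wide path in $\{x:|x|\ge s+s'\}$, and let $g\in\pr_s\gamma$ lie on $[1,x]$ with $x\in\gamma$. By (W2) we can follow $\gamma$ from $x$ until $(x|\cdot)_g$ first becomes at most $D$. Call this subpath $\gamma_g$. Then $g^{-1}\gamma_g$ is wide and stays at distance at least $s'$ from $1$. Every $x'\in\gamma_g$ satisfies $(x|x')_g>\delta$, and hence $(1|x')_g\le\delta$. It follows that the point of $[g,x']$ at distance $s'$ from $g$ is within $6\delta$ of the point of $[1,x']$ in $S(s+s')$. Summing over $h\in\pr_{s'}(g^{-1}\gamma_g)$ and then over $g$ shows that $\rho\star\rho'$ is a sieve.

If $(g,h)$ contributes to $z$, then $g$ is within $8\delta$ of the point of $[1,z]$ in $S(s)$. So each $z$ involves boundedly many pairs, and each pair boundedly many $z$. This gives the estimate.
\end{proof}

\begin{proposition}\label{criterion}
We have $\Cdim\partial G<2$ if and only if, for every $D$, the infimum of $\|\rho\|$ over sieves of level $s$ tends to $0$ as $s\to\infty$. In this case every finitely generated non-elementary subgroup of $G$ has positive first $L^2$-Betti number.
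\end{proposition}

\begin{proof}
Take an Ahlfors $Q$-regular metric on $\partial G$ with $Q<2$, quasisymmetric to a visual metric. Let $O(g)$ be the set of endpoints of rays from $1$ that pass within a large fixed distance of $g$, and let $r(g)$ be its diameter. These shadows are uniformly comparable to balls, they have bounded overlap for $g$ in a given sphere, and $r(g)\le Ce^{-c|g|}$; compare \cite{BP}. Thus $\sum_{S(s)}r(g)^Q\le C$, and so $r\in\ell^2(G)$. Shadows of points at distance at most $4\delta+1$ intersect. By (W1), a fixed multiple of $r|_{S(s)}$ is therefore a sieve for all large $s$.

Moreover, let $H$ be a finitely generated non-elementary subgroup and let $\xi$ be one of its limit points. The function $g\mapsto\operatorname{dist}(\xi,O(g))$ has square-summable differential on $G$, and hence on $H$. It has no limit at infinity in $H$. Since $H$ is non-amenable, $b_1^{(2)}(H)>0$.

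For the converse we use the theorem of Carrasco Piaggio \cite{CP}, also due to Keith and Kleiner, that conformal dimension is the critical exponent of combinatorial modulus. Take a visual metric with parameter $\varepsilon$. Let $Z_m$ be a maximal $e^{-\varepsilon m}$-separated subset of $\partial G$, and join two of its points when their distance is at most a large fixed multiple of $e^{-\varepsilon m}$. The theorem gives $\Cdim\partial G\le p$ provided that there are $\eta_k\to0$, for $k$ in some infinite set, with the following property: for all $m$ and $\xi\in Z_m$, some non-negative function on $Z_{m+k}$ of $\ell^p$-norm at most $\eta_k$ has sum at least $1$ on every path from $B(\xi,e^{-\varepsilon m})$ to the complement of $B(\xi,2e^{-\varepsilon m})$.

Take $D$ large and a sieve $\rho$ with $C_\star\|\rho\|<1$. Then $C_\star\|\rho\|_p<1$ for some $p<2$, so Lemma~\ref{product} yields sieves $\rho_k$ of arbitrarily large levels $k$ with $\|\rho_k\|_p\to0$. Given $m$ and $\xi$, let $g\in S(m)$ lie on a ray from $1$ to $\xi$. On $B(\xi,3e^{-\varepsilon m})$ we have $(\cdot|\cdot)_g=(\cdot|\cdot)-m+O(1)$. For $\zeta\in Z_{m+k}$ in this ball, let $x_\zeta$ be the point at distance $k+C$ from $g$ on a ray from $g$ to $\zeta$. The map $\zeta\mapsto x_\zeta$ has bounded multiplicity. Joining the points $g^{-1}x_\zeta$ by geodesics turns a path crossing the annulus into a wide path in $\{x:|x|\ge k\}$. Hence $\zeta\mapsto\sum_{d(gh,x_\zeta)\le C'}\rho_k(h)$ is a function as required.
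\end{proof}

\subsection{Short chains}
When the conformal dimension is at least $2$, exponentially many geodesics are homologous to chains of bounded $\ell^2$-norm.

\begin{proposition}\label{short}
Suppose that $\Cdim\partial G\ge2$. There are $c_0,C_0>0$ such that for every $\eta>0$ and every finite-index subgroup $G_0$, the following exist for arbitrarily large $L$: a set $Y\subseteq G_0\cap S(L)$ with $|Y|\ge e^{c_0L}$, and finite real $1$-chains $u$ and $r_y$ for $y\in Y$, such that
\[
\|u\|\le C_0,\qquad\|r_y\|\le\eta,\qquad\gamma_y+yu-u-r_y\in B_1(\wK;\RR).
\]
\end{proposition}

\begin{proof}
Fix $D$ for which the condition of Proposition~\ref{criterion} fails. For every non-negative $\ell^2$-function $\varrho$ on edges, there are simple wide paths of arbitrarily small $\varrho$-length outside any given ball. Indeed, otherwise (W1) would show that a fixed multiple of $g\mapsto\sum_{d(g,e)\le C}\varrho(e)$ is a sieve at every large level, and the norms of these sieves tend to $0$.

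Let $s$ be large, and let $\gamma$ be any simple wide path outside $B(2s)$. Recall that for a small fixed $\varepsilon>0$ there are metrics $d_g$ on $G$ such that $d_g(x,y)$ is uniformly comparable to $e^{-\varepsilon(x|y)_g}$ for $x\ne y$. For $g\in\pr_s\gamma$, property (W2) gives $a,x\in\gamma$ with $d_g(a,x)\ge c$. Choose $t$ uniformly in $(0,c]$, and let $\mu_g$ be the distribution of the first vertex of $\gamma$, on the way from $a$ to $x$, at which $d_g(a,\cdot)\ge t$.

If a geodesic from $g$ to this vertex passes through a given vertex $z$ with $d(g,z)=k$, then $|t-d_g(a,z)|\le Ce^{-\varepsilon k}$. This event therefore has probability at most $Ce^{-\varepsilon k}$. Let $u_g$ be the $\mu_g$-average of geodesics issuing from $g$, so that $\partial u_g=\mu_g-g$. Then $g^{-1}u_g$ lies in the set
\[
\mathcal K=\Big\{u:\sum_{d(1,e)=k}u(e)^2\le Ce^{-\varepsilon k}\text{ for all }k\Big\},
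\]
which is compact in $\ell^2$ and independent of $s$ and $\gamma$. The same probability estimate with base point $1$ gives $|\pr_s\gamma|\ge ce^{\varepsilon s}$.

For $g,h\in\pr_s\gamma$ put $w=g\gamma_{g^{-1}h}+u_h-u_g$. Its boundary $\mu_h-\mu_g$ is also the boundary of a chain $w'$ on $\gamma$ with coefficients in $[-1,1]$. Let $\Pi$ be the orthogonal projection onto the complement of the finite $1$-cycles. For fixed $s$, all the vectors $\Pi w$ lie in a compact subset of the image of $\Pi$ that does not depend on $\gamma$. Put $\eta'=\eta/4$ and choose a finite $\eta'$-net $v_1,\dots,v_m$ in this subset.

We now choose $\gamma$ to have length at most $\eta'^2$ for $\varrho=\sum|v_j|$. Since $\langle w,v_j\rangle=\langle w',v_j\rangle$, for a suitable $j$ we get
\[
\|\Pi w\|^2\le\eta'\|\Pi w\|+\langle w',v_j\rangle\le\eta'\|\Pi w\|+\eta'^2.
\]
Thus $\|\Pi w\|\le2\eta'$ for all $g,h\in\pr_s\gamma$.

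By compactness of $\mathcal K$, some subset of $\pr_s\gamma$, of proportion independent of $s$, lies in one left coset of $G_0$ and has all the chains $h^{-1}u_h$ within $\eta'$ of each other. Fix $g$ in this subset and put $u=g^{-1}u_g$. For $h$ in the subset, the element $y=g^{-1}h$ lies in $G_0\cap B(2s)$ and satisfies $\|\Pi(\gamma_y+yu-u)\|<\eta$. This gives $r_y$. Finally, let $Y$ consist of those $y$ having the most frequent length $L$. We may take $c_0=\varepsilon/3$.
\end{proof}

\subsection{Primitives}
We will twice use the following standard fact about potentials on a connected graph.
\begin{enumerate}
\item[(P)] Let $\alpha$ be a real $1$-cochain and $\varrho$ a non-negative function on edges. If $|\alpha(\gamma)|$ is at most the $\varrho$-length of $\gamma$ for every simple loop $\gamma$, then $|\alpha+\partial^*f|\le\varrho$ for some function $f$.
\end{enumerate}
One takes $f(x)$ to be the infimum of $\varrho(\gamma)-\alpha(\gamma)$ over paths $\gamma$ from a base point to $x$.

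The next lemma is a quantitative relative of Bourdon's theorem \cite{B2} that second $\ell^p$-cohomology vanishes above the conformal dimension.

\begin{lemma}\label{primitive}
Let $\varphi$ be a finitely supported real $2$-cochain on $\wK$ that vanishes on finite $2$-cycles, and let $D$ be large. There is $C$ such that for every sieve $\rho$ of large level, some finitely supported $1$-cochain $\alpha$ satisfies
\[
|(\varphi-\partial^*\alpha)(\sigma)|\le C\sum_{d(g,\sigma)\le C}\rho(g)\qquad\text{for all $2$-cells }\sigma.
\]
\end{lemma}

\begin{proof}
Write $\varphi=\partial^*\alpha_0$, with no condition on the support of $\alpha_0$. A geodesic triangle can be cut into loops of bounded length, only boundedly many of which come near a given point. So $\alpha_0$ is bounded on geodesic triangles, and it vanishes on those that avoid some fixed ball $B(D_0)$. Let $D>D_0+2$.

Cut a loop $\gamma$ far from $1$ at vertices $x_0,\dots,x_k=x_0$, where $x_{j+1}$ is the first vertex after $x_j$ with $(x_j|x_{j+1})\le D$, or the end of the loop if there is none. Geodesics from $x_j$ to the vertices of the piece following it avoid $B(D_0)$. Hence replacing this piece by $[x_j,x_{j+1}]$ does not change $\alpha_0(\gamma)$. Coning the resulting polygon to $1$ gives $|\alpha_0(\gamma)|\le Ck$, and $\alpha_0(\gamma)=0$ if $k=1$. So $|\alpha_0(\gamma)|\le2C(k-1)$, and $\gamma$ has $k-1$ wide pieces.

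Let $s$ be the level of $\rho$, and consider the graph formed by the edges $e$ with $s+\ell\le d(1,e)\le s+3\ell$. By the above, (P) applies to each of its components with $\varrho(e)=C\sum_{d(g,e)\le C}\rho(g)$. Modify $\alpha_0$ by a coboundary accordingly, and let $\alpha$ be its restriction to the edges with $d(1,e)\le s+2\ell$.
\end{proof}

\section{Obstructions to expansion}

Throughout this section $(X_i)_i$ is an $(n-2)$-cocycle expander over $\A\neq0$ along a Farber chain. The group $G$ is hyperbolic by \cite{KN}, and we assume that $\Cdim\partial G\ge2$. Put
\[
\Lambda=C_1(K_i;\ZZ)/B_1(K_i;\ZZ).
\]
Its torsion subgroup is that of $H_1(K_i;\ZZ)\cong H^{n-1}(X_i;\ZZ)$.

\subsection{Coefficients with torsion}
Let $\Lambda_\eta$ be the set of classes in $\Lambda$ that have, over $\RR$, a representative of norm at most $\eta\sqrt I$. Suppose that an integral chain equals $\partial q+r$, with $q$ real and $\|r\|\le\sqrt I$. Subtracting $\partial\lfloor q\rfloor$ leaves an integral chain of $\ell^1$-norm at most $CI$. Counting such chains gives
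\begin{equation}\label{upper}
|\Lambda_1|\le e^{C_1I},
\end{equation}
where $C_1$ depends only on $K$. Expansion gives a lower bound whose exponent does not depend on $\eta$.

\begin{lemma}\label{lower}
There is $c_1>0$ such that for every $a\in\A\smallsetminus\{0\}$, every $\eta>0$ and all large $i$, the map $\Lambda\to\Lambda\otimes\A$ given by $x\mapsto x\otimes a$ takes at least $e^{c_1I}$ values on $\Lambda_\eta$.
\end{lemma}

\begin{proof}
Let $v$ be the valence of the Cayley graph. Choose $\theta>0$ with $v^\theta\le e^{c_0/4}$, and take $R$ from Lemma~\ref{isolated} applied to $\theta/20$. Let $\tau>0$ be small in terms of these constants. Finally, take $L$ large and $Y$ as in Proposition~\ref{short}, so that every $\gamma_y$ with $y\in Y$ is homologous to a finite chain of norm at most $2C_0+1$.

A \emph{random segment} is $\pm\omega\gamma_y$, where the sign, the generic vertex $\omega$ and the element $y\in Y$ are uniform and independent. It passes within $R$ of a given vertex with probability at most $2(L+1)|B(R)|/I$. Let $\mathbf s$ be a sequence of $J=\lfloor\tau I/L\rfloor$ independent random segments. Say that a segment is \emph{covered} by $\mathbf s$ if all but at most $\theta L$ of its vertices are within $R$ of $\mathbf s$.

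We first show that a further independent random segment is covered with probability at most $e^{-c_0L/2}$. For $|w|\le L$ put
\[
\nu(w)=\frac{2J}{I|Y|}\,\big|\{(g,y)\in G\times Y: g\gamma_y\text{ passes within $R$ of $1$ and of $w$}\}\big|.
\]
If $x$ and $xw$ are vertices of a segment, then $\nu(w)$ bounds the expected number of members of $\mathbf s$ that pass within $R$ of both. A geodesic passing within $R$ of $1$ is within $R$ of boundedly many points of each sphere. Therefore $\sum_{w\in S(t)}\nu(w)\le C_R\tau$ for all $t$, where $C_R$ depends only on $R$ and $K$.

Suppose that $\omega\gamma_y$ is covered. Take its first vertex that is within $R$ of some member of $\mathbf s$, go to its last vertex within $R$ of the same member, and repeat with the remaining vertices. This produces some number $k$ of disjoint intervals, associated with distinct members of $\mathbf s$, which contain all but at most $\theta L+k$ edges.

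There are at most $\binom{L+1}{k}^2$ systems of $k$ intervals. A given system occurs with probability at most $\prod_j\nu(w_j)$, where $w_j$ is the element read by $\gamma_y$ along the $j$th interval. The elements $w_j$ and the labels of the remaining edges determine $y$. The sum over $y\in Y$ of the probabilities that $\omega\gamma_y$ is covered is thus at most
\[
\sum_k\binom{L+1}{k}^2v^{\theta L+k}(C_R\tau)^k\le v^{\theta L}\big(1+\sqrt{vC_R\tau}\big)^{2L+2}\le e^{c_0L/2}.
\]
Dividing by $|Y|$ gives the asserted bound.

Call $\mathbf s$ \emph{typical} if
\begin{enumerate}
\item[(i)] the sum of its members represents an element of $\Lambda_\eta$;
\item[(ii)] at most $\theta JL/10$ vertices of its members, counted with multiplicity, are within $R$ of another member;
\item[(iii)] it covers a random segment with probability at most $10e^{-c_0L/2}$.
\end{enumerate}
Because of the random signs, the sum in (i) has a real representative whose expected squared norm is at most $(2C_0+1)^2\tau I/L$. The expected number in (ii) is at most $8\tau|B(R)|JL$. By Markov's inequality, $\mathbf s$ is typical with probability at least $1/2$.

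Suppose that $\mathbf s$ and $\mathbf s'$ are typical and that their sums have the same image in $\Lambda\otimes\A$. Then Lemma~\ref{isolated} applies to these $2J$ segments, with coefficients $\pm a$. A vertex of $\mathbf s'$ that is not within $R$ of $\mathbf s$ is isolated, or is counted in (ii), or is within $R$ of an endpoint of its segment. For large $L$ there are at most $3\theta JL/10$ such vertices. Hence $\mathbf s$ covers at least half of the members of $\mathbf s'$. For fixed typical $\mathbf s$ and random $\mathbf s'$, condition (iii) bounds the probability of this event by
\[
2^J\big(10e^{-c_0L/2}\big)^{J/2}\le e^{-c_0\tau I/10}.
\]
Typical sequences therefore have at least $\frac12e^{c_0\tau I/10}$ different images. We take $c_1=c_0\tau/20$.
\end{proof}

We write $\Lambda[m]$ for the subgroup annihilated by $m$. The comparison of dilates with reduction modulo $p$ in the next proof is familiar from additive combinatorics; see \cite{GMT}.

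\begin{proposition}\label{torsion}
If $\A$ has an element of order $p^k$, where $p$ is prime and $k\ge1$, then
\[
\liminf_{i\to\infty}\frac1I\log\big|\Lambda[p^k]/\Lambda[p^{k-1}]\big|\ge c_1.
\]
\end{proposition}

\begin{proof}
Let $a$ have order $p^k$. Put $\Lambda'=p^{k-1}\Lambda$ and $\Lambda'_\eta=p^{k-1}\Lambda_\eta$, and note that $\Lambda'[p]\cong\Lambda[p^k]/\Lambda[p^{k-1}]$. Lemma~\ref{lower}, applied to $p^{k-1}a$, shows that for large $i$ the set $\Lambda'_\eta$ meets at least $e^{c_1I}$ cosets of $p\Lambda'$. Since $\Lambda'_{(p+1)\eta}$ contains $\Lambda'_\eta+\{px:x\in\Lambda'_\eta\}$, we obtain
\[
|\Lambda'_{(p+1)\eta}|\ge e^{c_1I}\,|\Lambda'_\eta|\,/\,|\Lambda'[p]|.
\]
Apply this with $\eta=(p+1)^{-j}$ for $j=1,\dots,m$. By \eqref{upper}, we get $\log|\Lambda'[p]|\ge(c_1-C_1/m)I$ for large $i$, and $m$ is arbitrary.
\end{proof}

\subsection{Coefficients of infinite order}
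For $g,h\in G$ let $V_i(g,h)\subseteq\Lambda\otimes\QQ$ be spanned by the chains $\omega\gamma_g$ and $\omega\gamma_h$, where $\omega$ runs over all vertices. By the approximation theorem of L\"uck and Farber \cite{L1,Fa}, the limit
\[
\beta(g,h)=\lim_{i\to\infty}\frac{\dim V_i(g,h)}I-1
\]
exists, and $\beta(g,h)+1$ is the difference of the von Neumann ranks of two matrices over $\ZZ G$.

\begin{lemma}\label{rank}
If $\A$ has an element of infinite order and $\langle g,h\rangle$ is non-elementary, then $\beta(g,h)>0$.
\end{lemma}

\begin{proof}
The space $V_i(g,h)$ contains $\omega\gamma_w$ for every $w\in\langle g,h\rangle$. As this subgroup is infinite and the chain is Farber, $\partial$ has rank $I-o(I)$ on $V_i(g,h)$. Suppose that $\beta(g,h)\le0$. Then the kernel of $\partial$ on $V_i(g,h)$ has dimension $o(I)$.

Choose a quasi-isometrically embedded free subgroup of $G$ of rank two inside $\langle g,h\rangle$, and let $W$ be its set of positive words of length $m$. Their lengths in $G$ lie between $m/C_2$ and $C_2m$, for some constant $C_2$. Take $R$ from Lemma~\ref{isolated} with $\theta=1/(5C_2^2)$, and let $m$ be large.

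Form random sets of vertices $U$ and $U'$ by including each vertex in each set independently with probability $\tau=10\cdot2^{-m}$. Select the segment $\omega\gamma_w$, where $w\in W$, if $\omega\in U$ and $\omega w\in U'$. The expected number of selected segments is $(10-o(1))\tau I$. Call a selected segment \emph{crowded} if more than a quarter of its vertices are within $R$ of other selected segments.

Condition on $\omega\gamma_w$ being selected. Another segment $\omega\gamma_{w'}$ with the same initial vertex is selected with probability $\tau$. By the Morse lemma it is within $R$ of at most $C(k+R)$ vertices of $\omega\gamma_w$, where $k$ is the length of the common prefix of $w$ and $w'$. These segments account for $O(R)$ vertices in expectation, and so do those with the same terminal vertex. Every other segment is selected with probability $\tau^2$, and together these account for $O(m^2|B(R)|2^m\tau^2)$ vertices. So for large $m$ the expected number of crowded segments is at most $\tau I$.

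The space of linear relations among the selected segments in $\Lambda\otimes\QQ$ has dimension at least their number minus $|U|+|U'|+o(I)$. Comparing expectations, we find an outcome in which this dimension exceeds twice the number of crowded segments. Some relation has at least as many non-zero coefficients as this dimension, so more than half of its segments are not crowded. Each of those has at least $m/(2C_2)$ isolated vertices. Clearing denominators and multiplying by an element of infinite order in $\A$, we contradict Lemma~\ref{isolated}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\Cdim\partial G\ge2$.

In case (a), let $\A$ have an element of prime order $p$. Since $H^{n-2}(X_i;\A)=0$, the universal coefficient theorem gives $\operatorname{Tor}(H^{n-1}(X_i;\ZZ),\A)=0$. Hence $\Lambda[p]=0$, contradicting Proposition~\ref{torsion}.

In case (b), Proposition~\ref{torsion} applies to infinitely many prime powers, always with the same $c_1$. This contradicts \eqref{upper}, because $\Lambda_1$ contains the torsion subgroup of $\Lambda$.

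In case (c), the group $G$ has a torsion-free finite-index subgroup $G_0$ that embeds in a congruence subgroup of a $p$-adic general linear group. By Farkas--Linnell \cite{FL}, matrices over $\ZZ G_0$ have integral von Neumann rank. Thus $\beta(g,h)$ is always an integer multiple of $\beta_0=1/[G:G_0]$.

Apply Proposition~\ref{short} to $G_0$ and a small $\eta$. Translation lengths of non-trivial elements of $G_0$ are bounded away from $0$, so a cyclic subgroup of $G_0$ has $O(L)$ elements in $S(L)$. Hence $Y$ contains non-commuting elements $g,h$, and $\beta(g,h)\ge\beta_0$ by Lemma~\ref{rank}. For large $i$ we can therefore choose $I+k$ independent vectors among the $\omega\gamma_g$ and $\omega\gamma_h$, where $k=\lceil\beta_0I/2\rceil$.

We estimate the volume spanned by these vectors in the quotient norm on $\Lambda\otimes\RR$, using integrality as in \cite{L1}. Adjoin to them a basis of $B_1(K_i;\RR)$ consisting of boundaries of $2$-cells. The resulting integral vectors are independent, so they span volume at least $1$. Each boundary has norm at most $\ell$. Our volume is therefore at least $e^{-CI}$.

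On the other hand, for $y\in\{g,h\}$ the class of $\omega\gamma_y$ is that of $\omega u\pm(\omega y)u+\omega r_y$. So the matrix formed by our vectors has squared Hilbert--Schmidt norm at most $CI$, and it is within squared Hilbert--Schmidt distance $3\eta^2I$ of a matrix of rank at most $I$. Apply the inequality of arithmetic and geometric means separately to its $I$ largest and $k$ smallest squared singular values. The volume is then at most $C^{I/2}(3\eta^2I/k)^{k/2}$. The constants do not depend on $\eta$, so for small $\eta$ the two bounds are incompatible.
\end{proof}

\section{Construction of expanders}

Now let $G$ be hyperbolic and virtually compact special, with $\Cdim\partial G<2$. A Farber chain in a finite-index subgroup is a Farber chain in $G$, so we may pass to such subgroups. In particular, we assume that $X$ is orientable and $G$ is torsion-free. If $G$ is free, then $K$ can be taken to be a graph, and every chain is a cocycle expander by Lemma~\ref{duality}. We assume from now on that $G$ is not free.

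\begin{lemma}\label{splitting}
After passing to a finite-index subgroup, $G$ is an HNN extension of a finitely generated free quasi-convex subgroup $H$ along finitely generated subgroups.
\end{lemma}

\begin{proof}
By \cite{BM} we have $\operatorname{cd}G\le2$, so there is an equivariant projection $\pi$ of $C_2(\wK;\RR)$ with kernel $Z_2(\wK;\RR)$. Let $z$ be a square-summable $2$-cycle, and put $\varphi=\pi^*1_\sigma$ for a $2$-cell $\sigma$. By Proposition~\ref{criterion} and Lemma~\ref{primitive}, the number $\langle\varphi,z\rangle=\langle\varphi-\partial^*\alpha,z\rangle$ is arbitrarily small. Hence $\pi z=0$, so $z$ is a limit of finite cycles. This means that $b_2^{(2)}(G)=0$.

By Kielak--Linton \cite{KL} (see also \cite{Fi}), a hyperbolic virtually compact special group with $\operatorname{cd}_\QQ\le2$ and $b_2^{(2)}=0$ is virtually free-by-cyclic. So we may assume that $G$ maps onto $\ZZ$ with free kernel. By Bieri--Strebel \cite{BS}, the finitely presented group $G$ is then an HNN extension of a finitely generated subgroup $H$ of this kernel along finitely generated subgroups.

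Linton \cite[Corollary~1.2]{Li} proved that a finitely generated free-by-cyclic group is locally quasi-convex unless it contains a mapping torus of a non-trivial finitely generated free group. Such mapping tori have vanishing $L^2$-Betti numbers \cite{L2}, so Proposition~\ref{criterion} excludes them.
\end{proof}

We take $K$ to be the standard presentation complex of this HNN extension. It is aspherical, and its generators are a basis of $H$ and the stable letter.

\subsection{A contracting kernel}
A \emph{kernel} is a $G$-invariant real function $a(\sigma,\sigma')$ on pairs of cells of $\wK$ of given dimensions, with finitely many non-zero entries in each row. Equivalently, it is a matrix over $\RR G$. It acts on the chains of every cover $M\backslash\wK$, and we write $\|a\|_M$ for its $\ell^2$ operator norm there. Let $|a|$ be the entrywise absolute value. Taking $\ell^2$-norms along fibres shows that
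\begin{equation}\label{monotone}
\|a\|_{M'}\le\big\||a|\big\|_M\qquad\text{whenever }M'\le M.
\end{equation}

\begin{proposition}\label{contraction}
There are a finite-index subgroup $N_0$, a normal subgroup $M$ of $N_0$ with $N_0/M$ free, and kernels $P$ and $E$, such that $P\partial+E$ is the identity on $2$-chains and $\||E|\|_M\le1/4$.
\end{proposition}

\begin{proof}
Choose $D$ so that Lemma~\ref{primitive} applies to the indicator function of every $2$-cell based at $1$. Let $C_H$ be $\delta$ plus the quasi-convexity constant of $H$. By a coset we mean a left coset of $H$.

Let $\rho'$ be the indicator function of the set of $h\in S(s')$ such that no coset passes within $C_H+20\delta$ of both $1$ and $h$. This is a sieve for large $s'$. Otherwise (W1) would give sequences that leave every ball and stay near finitely many fixed cosets. A Hausdorff limit of these would be a non-degenerate continuum in a finite union of translates of $\partial H$, which is impossible because $H$ is free. Fix such an $s'$.

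By Proposition~\ref{criterion} there is a sieve $\rho$, of some level $s$, with $C_\star^2\|\rho\|\|\rho'\|\le1/2$. Let $\rho_j=\rho\star\rho'\star\dots\star\rho\star\rho'$, with $2j$ factors multiplied from left to right. Then $\|\rho_j\|\le2^{-j}$. Apply Lemma~\ref{primitive} to $\rho_j$ and each $2$-cell based at $1$, and extend equivariantly. This gives $P$ and $E$ with $P\partial+E=\mathrm{id}$. The entries of $E$, as elements of $\RR G$, have $\ell^2$-norm at most $C2^{-j}$. They are supported within $C$ of $\supp\rho_j$, and hence in $B(t)$, where $t=j(s+s')+C$.

Call a geodesic \emph{good} if none of its subpaths of length $t_0$ lies within $C_H$ of a coset. We claim that for some $t_0$ independent of $j$, all geodesics from $1$ to the supports of the entries of $E$ are good.

Indeed, for $z\in\supp\rho_j$ there are points $1=z_0,\dots,z_{2j}=z$ with $|z_{k+1}|=|z_k|+|h_k|$ and $d(z_kh_k,z_{k+1})\le6\delta$, where $h_k$ lies alternately in $\supp\rho$ and $\supp\rho'$. Thus $(z_k|z_{k+1})\ge|z_k|-3\delta$, and downward induction gives $(z_k|z)\ge|z_k|-4\delta$. Consider a geodesic from $1$ to a point within $C$ of $z$. Apart from those in a terminal part of bounded length, it passes within $12\delta$ of all the points $z_k$. So every subpath of length $t_0=3(s+s')+C'$ passes within $20\delta$ of $z_k$ and $z_kh_k$ for some $h_k\in\supp\rho'$. The definition of $\rho'$ proves the claim.

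Let $\mathcal G$ be the set of endpoints of good geodesics from $1$ of length at most $t$. By thinness of triangles, two elements of $\mathcal G$ in the same coset are at distance at most $2t_0+2$.

Let $\T$ be the Bass--Serre tree and $o$ the vertex fixed by $H$. The quasi-convex subgroup $H$ is separable \cite{HW}, so there is a finite-index normal subgroup $N_0$ such that $B(t)o$ injects into $N_0\backslash\T$. Let $M$ be generated by the vertex stabilisers in $N_0$. Then $M$ is normal in $G$, the group $N_0/M$ is free, and $M\backslash\T$ is a tree. We keep writing $o$ for the image of $o$ in this tree.

The rest follows Haagerup's argument \cite{Ha}. For $x\in G/M$ put
\[
U(x)=\{g\in\mathcal G:xgo\in[xo,o]\}.
\]
This set meets at most $t+1$ cosets, so $|U(x)|\le C(t+1)$ with $C$ independent of $j$. Let $a$ be an entry of $|E|$ and let $g\in\supp a$. The path $x\gamma_g$ projects to a path in the tree, and so it visits the median of $xo$, $xgo$ and $o$. Cutting $\gamma_g$ there gives $g=g_1g_2$ with $g_1\in U(x)$ and $g_2^{-1}\in U(xg)$.

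Let $f,f'\in\ell^2(G/M)$ be non-negative. Substituting $y=xg_1$, we get
\[
\sum_{x,g}a(g)f(x)f'(xg)\le\sum_y\sum_{(g_1,g_2)}a(g_1g_2)F_y(g_1)F'_y(g_2).
\]
Here $(g_1,g_2)$ runs over all cuts of the paths $\gamma_g$, and
\[
F_y(g_1)=f(yg_1^{-1})1_{U(yg_1^{-1})}(g_1),\qquad F'_y(g_2)=f'(yg_2)1_{U(yg_2)}(g_2^{-1}).
\]
The inner sum is at most $\sqrt{t+1}\,\|a\|\|F_y\|\|F'_y\|$, where $\|a\|$ is the $\ell^2$-norm of the coefficients. Also $\sum_y\|F_y\|^2\le C(t+1)\|f\|^2$, and likewise for $F'$. Hence $\||E|\|_M\le C(t+1)^{3/2}2^{-j}$, which is at most $1/4$ for large $j$.
\end{proof}

\subsection{Lifting}
We build the chain by iterated random lifts, in the spirit of Bilu--Linial \cite{BL}. We need the following extension of the strong convergence theorem of Bordenave--Collins \cite{BC}, due to Chen, Garza-Vargas, Tropp and van Handel \cite{CGTH} and to Cassidy \cite[Theorem~1.10]{Ca}.

Fix $k$ and a finitely generated free group $F$, and let $\Omega_m$ be the set of injections $\{1,\dots,k\}\to\{1,\dots,m\}$. Then there are homomorphisms $\psi_m\colon F\to\Sym(m)$ such that, for every matrix over $\mathbb CF$, the upper limit of its norms on the spaces $\ell^2_0(\Omega_m)$ of functions of mean zero is at most its norm on $\ell^2(F)$.

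\begin{proposition}\label{lifting}
For any sequence of kernels $a_1,a_2,\dots$ there is a Farber chain such that, for all $i>j$, the kernel $a_j$ has norm at most $2\||a_j|\|_M$ on the chains of $K_i$ orthogonal to those pulled back from $K_j$.
\end{proposition}

\begin{proof}
Put $F=N_0/M$, and suppose that $N_i\le N_0$ has been constructed. Choose a homomorphism $\phi\colon G\to\Sym(k)$ that is injective on $B(i)$. Let $N_i$ act on $\Omega_m$ through $\phi$ on the domain and through $\psi_m$ on the range.

As a representation of $\Sym(k)\times\Sym(m)$, the space $\ell_0^2(\Omega_m)$ embeds in the outer tensor product $\ell^2(\Sym(k))\otimes\ell^2_0(\Omega_m)$. A kernel acts on a representation induced from $N_i$ as a matrix over $\RR N_i$. So the upper limit, as $m\to\infty$, of the norms of $a_j$ on $\operatorname{Ind}_{N_i}^G\ell^2_0(\Omega_m)$ is at most its norm on $\operatorname{Ind}_{N_i}^G\ell^2(\Sym(k)\times F)$. The latter representation is a sum of copies of $\ell^2(M'\backslash G)$ with $M'\le M$. By \eqref{monotone}, for large $m$ each of $a_1,\dots,a_i$ satisfies the required bound on $\operatorname{Ind}_{N_i}^G\ell^2_0(\Omega_m)$.

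An element of $N_i\smallsetminus\ker\phi$ fixes a proportion of at most $1/(m-1)$ of $\Omega_m$, since for a fixed injection one value determines another. So for large $m$ the $G$-set induced from $\Omega_m$ has an orbit in which a proportion of at most $2^{-i}$ of the points are fixed by some element of $B(i)\smallsetminus\{1\}$. Take this orbit as $N_{i+1}\backslash G$.

The chains on $K_{i+1}$ orthogonal to those pulled back from $K_i$ correspond to a subrepresentation of $\operatorname{Ind}_{N_i}^G\ell^2_0(\Omega_m)$, which gives the norm bounds. Almost every point in the inverse limit of the orbits has trivial stabiliser. Using such a point as the base point makes the chain residual, and hence Farber.
\end{proof}

\subsection{From the spectral gap to the Hamming norm}
The operator $A=\sum_{j\ge0}E^jP$ on square-summable chains of $\wK$ satisfies $A\partial=\mathrm{id}$. For an integer $r\ge\ell$, let $a_r$ be the restriction of $|A|(\sigma,e)$ to pairs with $d(\sigma,e)\le r$. Let $a'_r$ be its restriction to pairs with $|d(\sigma,e)-r|\le\ell$, and put $f_r=2a'_r|\partial|$. Since $|A|\le\sum_j|E|^j|P|$ entrywise, there is $C_3$ such that
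\begin{equation}\label{tails}
\|a_r\|_M\le C_3,\qquad\lim_{r\to\infty}\|a'_r\|_M=0,\qquad\lim_{r\to\infty}\|f_r\|_M=0.
\end{equation}

\begin{lemma}\label{local}
In a finite cover of $K$, let $q$ be a real $2$-chain, $\sigma$ a $2$-cell, and $\E$ a set of edges.
\begin{enumerate}
\item[(i)] If $\supp\partial q\subseteq\E$ and $(a_r1_\E)(\sigma)\le1/2$, then $|q(\sigma)|\le(f_r|q|)(\sigma)$.
\item[(ii)] Suppose that $\E$ contains all edges of a set $T$ of $2$-cells, that $(a'_r1_\E)(\sigma)\le1/2$, and that $\partial q$ vanishes within distance $r$ of $\sigma$. Then $|q(\sigma)|\le C(r)\max_{\sigma'\notin T}|q(\sigma')|$, where $C(r)$ is the largest row sum of $f_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift everything to $\wK$. The cochain $\alpha=A(\sigma,\cdot)$ has coboundary $1_\sigma$, so it takes integer values on loops. Let $\E'$ consist of the lifted edges $e$ of $\E$ with $d(\sigma,e)\le r$ in case (i), and with $|d(\sigma,e)-r|\le\ell$ in case (ii). In both cases $\sum_{\E'}|\alpha|\le1/2$.

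If $\gamma$ is a simple loop with $\alpha(\gamma)\ne0$, then $\sum_\gamma|\alpha|\ge1$, and therefore $|\alpha(\gamma)|\le2\sum_{\gamma\smallsetminus\E'}|\alpha|$. By (P), there is a cochain with coboundary $1_\sigma$ that vanishes on $\E'$ and is bounded by $2|\alpha|$. Let $\alpha'$ be its restriction to the edges within $r$ of $\sigma$. In both cases $\langle\alpha',\partial q\rangle=0$, so
\[
q(\sigma)=\langle1_\sigma-\partial^*\alpha',q\rangle.
\]
The cochain $1_\sigma-\partial^*\alpha'$ is supported on cells that have edges on both sides of the truncation, and it is bounded by $f_r(\sigma,\cdot)$. In case (ii) it also vanishes on the lifts of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
Virtually compact special groups are linear \cite{HW}, so necessity follows from Theorem~\ref{main}(c). For sufficiency, apply Proposition~\ref{lifting} to $E$ and all the kernels $a_r,a'_r,f_r$. We verify the condition of Lemma~\ref{duality}, first over $\RR$.

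There is $j$ such that $E$ has norm at most $1/2$ on the chains orthogonal to those pulled back from $K_j$. On these chains $\partial$ is uniformly bounded below, as $P\partial=\mathrm{id}-E$. Hence all real $2$-cycles are pulled back from $K_j$, and the non-zero spectrum of $\partial^*\partial$ on $2$-chains lies in a compact subset of $(0,\infty)$ independent of $i$.

Suppose that no $\kappa$ works. Then there is a sequence of non-zero boundaries $b$ in the covers $K_i$ for which the ratio of the least Hamming norm of a filling to $\|b\|_\Ham$ tends to infinity. Necessarily $\|b\|_\Ham=o(I)$. The estimates below hold far enough along this sequence.

Call a sequence of chains $w$ \emph{thin} if $\|w\|_1=o(\sqrt I\,\|w\|)$. The projection of a thin sequence to the chains pulled back from any fixed cover has norm $o(\|w\|)$. Therefore
\begin{equation}\label{thin}
\|aw\|\le3\|a\|_M\|w\|\qquad\text{for thin $w$ and fixed }a\in\{a_r,a'_r,f_r\}.
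\end{equation}
Non-zero chains with support of size $o(I)$ are thin. So are non-zero $2$-chains $w$ orthogonal to all cycles and satisfying $\|\partial w\|_\Ham=o(I)$. Indeed, approximate $1/x$ on the non-zero spectrum by a polynomial $\chi$. Then $w$ is approximated, with arbitrarily small relative error, by the chain $\chi(\partial^*\partial)\partial^*\partial w$, whose support has size $o(I)$.

Fix an integer $k\ge1+36C_3^2(\ell+1)$. Using \eqref{tails}, choose first $r_0$ and then $r$ such that
\[
72k\ell\,\|a'_{r_0}\|_M^2\le1/3,\qquad9\|f_r\|_M^2\big(1+C(r_0)^2\big)<1.
\]
Choose an integer $\kappa\ge1$ such that at most $\kappa/3$ two-dimensional cells lie within $r_0$ of any edge, and put $m=\kappa\|b\|_\Ham$. For a $2$-chain $q$, let $q_1\ge q_2\ge\cdots$ be the absolute values of its coefficients, and put $t_m(q)=(\sum_{l>m}q_l^2)^{1/2}$.

Choose a filling $q$ of $b$ that minimises $t_m(q)$. By assumption $t_m(q)>0$. Let $q'$ be obtained from $q$ by deleting its $m$ largest coefficients. By minimality $q'$ is orthogonal to all cycles. The set $\E=\supp\partial q'$ has at most $(\ell+1)m$ elements, so $q'$ is thin. By \eqref{thin}, at most $36C_3^2(\ell+1)m$ cells $\sigma$ satisfy $(a_r1_\E)(\sigma)>1/2$. On all other cells Lemma~\ref{local}(i) gives $|q'|\le f_r|q'|$. Hence
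\begin{equation}\label{fast}
t_{km}(q)\le3\|f_r\|_M\,t_m(q).
\end{equation}

Now let $T$ consist of the cells carrying the $2km$ largest coefficients of $q$, and let $\E$ be the set of their edges. By \eqref{thin} and the choice of $r_0$, at most $m/3$ cells $\sigma$ satisfy $(a'_{r_0}1_\E)(\sigma)>1/2$. At most $m/3$ cells lie within $r_0$ of $\supp b$. So Lemma~\ref{local}(ii) applies to one of the $m$ largest coefficients, and gives $q_m\le C(r_0)q_{2km}$. Since $t_{km}(q)^2\ge km\,q_{2km}^2$, we obtain
\[
t_m(q)^2\le km\,q_m^2+t_{km}(q)^2\le\big(1+C(r_0)^2\big)t_{km}(q)^2.
\]
Together with \eqref{fast}, this contradicts the choice of $r$. We have proved the filling inequality over $\RR$.

Finally, let $\A$ be torsion-free and let $b=\partial q_0$ over $\A$. The coefficients of $q_0$ generate a free abelian group $\A_0$ of finite rank, which we embed in $\RR$. Let $q$ be a real filling of $b$ satisfying the filling inequality. The cycle $q-q_0$ is constant on the fibres of $K_i\to K_j$. If $\supp q$ contains no entire fibre, then these constants lie in $\A_0$, and so do the coefficients of $q$. Otherwise $\|q_0\|_\Ham$ is at most $\|q\|_\Ham$ times the number of $2$-cells of $K_j$. In both cases $b$ has a filling over $\A$ of linearly bounded Hamming norm.
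\end{proof}

We remark that Theorem~\ref{main} fails for general residual chains. Let $G$ be the reflection group of a right-angled dodecahedron $\Delta_0\subset\mathbb H^3$, so that $\Cdim\partial G=2$. Let each of the twelve generators act on its own factor of $(S^4)^{12}$ by the antipodal map. Then $X=G\backslash(\mathbb H^3\times(S^4)^{12})$ is a closed orientable manifold with $\pi_1(X)=G$ and $\pi_2(X)=0$. Repeatedly doubling along a face whose plane is nearest to a base point gives right-angled polyhedra $\Delta_i$ exhausting $\mathbb H^3$. Their reflection groups form a residual chain.

Over $\ZZ_3$, the chains of the barycentrically subdivided tiling form a projective resolution for $G$. Thus $H_2(X_i;\ZZ_3)=H_2(\Delta_i;\ZZ_3)=0$, and the proof of Lemma~\ref{duality} reduces expansion to a filling inequality in $\Delta_i$. The support of a non-zero cycle in $\Delta_i$ contains a simple loop, and subtracting a multiple of this loop removes at least half of its edges from the support. The loop has a filling of linear size in $\mathbb H^3$, which folds back into $\Delta_i$. So these covers form a coboundary expander over $\ZZ_3$ in codimension two.

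Our arguments leave some cases open. We do not know whether linearity can be removed from Theorem~\ref{main}(c), where it is used only to bound the denominators of von Neumann ranks. We also do not know whether the chain in Theorem~\ref{converse} can be chosen normal, or expanding over $\ZZ_2$.

\end{document}
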